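\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb, amsthm, mathtools}
\usepackage{hyperref}

\newcommand{\nd}{\dim_{\mathrm{nuc}}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Hil}{\mathcal{H}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\eps}{\varepsilon}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{theoremA}{Theorem A}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\title[The nuclear dimension of nuclear $^*$-homomorphisms]{The nuclear dimension of nuclear $^*$-homomorphisms into $\Z$-stable C*-algebras}
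\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every nuclear $^*$-homomorphism from an exact C*-algebra to an exact $\Z$-stable C*-algebra, or to a sequence algebra of such algebras, has nuclear dimension at most one. Neither algebra is assumed to be nuclear or simple, and there is no hypothesis on traces or fullness.
\end{abstract}

\maketitle

The nuclear dimension of Winter and Zacharias (\cite{WZ}) counts the order zero maps, or \emph{colours}, needed in completely positive approximations.
It makes sense for maps as well as for algebras (\cite{TW}), and exact computations for algebras usually rest on a statement about maps.
For example, Gardner and Tikuisis (\cite{GT}), following Brake and Winter (\cite{BW}), showed that an extension of $C(X)$ by the compact operators has nuclear dimension $\dim(X)$.
Their proof hinges on the fact that a certain order zero map from $C(X)$ to a sequence algebra costs a single colour, however large the dimension of $X$ is.
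The recent work on extensions by Evington, Faurot, and Schafhauser (\cite{EFS}) has a similar step.
One would like to know how generally such a collapse of dimension takes place.

In the purely infinite setting there is a definitive answer, due to Bosa, Gabe, Sims, and White: nuclear $\mathcal O_\infty$-stable $^*$-homomorphisms with separable exact domain have nuclear dimension at most one (\cite{BGSW}).
For the Jiang--Su algebra $\Z$ in place of $\mathcal O_\infty$, the known results need a nuclear \emph{algebra}.
The bound one was obtained for simple nuclear $\Z$-stable algebras in \cite{BBSTWW,CETWW,CE}, and for all separable nuclear $\Z$-stable algebras in a recent preprint of OpenAI (\cite{OAI}).
In this article we show that it is enough for the map to be nuclear.

\begin{maintheorem}\label{thm:Main}
Let $A$ be an exact C*-algebra. Let $B$ be either an exact $\Z$-stable C*-algebra, or of the form $\prod_n B_n/\bigoplus_n B_n$ with each $B_n$ exact and $\Z$-stable.
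Then every nuclear $^*$-homomorphism $\varphi:A\to B$ satisfies $\nd\varphi\leq 1$.
\end{maintheorem}

Thus a $^*$-homomorphism between such algebras has nuclear dimension $0$, $1$, or $\infty$, and the last value occurs exactly when it is not nuclear.
The case of an identity map is the dimension theorem of \cite{OAI}. We do not use that theorem, so we also obtain a new and short proof of it.
Theorem \ref{thm:Main} is not a formal consequence of that case, because a nuclear map comes only with completely positive factorizations, and these destroy the order zero property.
For instance, let a discrete group $\Gamma$ act amenably on a compact space $X$, and let $C$ be a unital exact $\Gamma$-C*-algebra admitting an equivariant ucp map $C(X)\to C$. Then the theorem applies to the inclusion $C^*_r(\Gamma)\to(C\rtimes_r\Gamma)\otimes\Z$, where both sides may be non-nuclear.
For sequence algebras, the point is that the same finite dimensional algebras serve for all $n$. This does not follow from bounds in each coordinate (see the discussion in \cite[Section 2]{EFS}).

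Behind Theorem \ref{thm:Main} is a one-colour statement of the kind used in \cite{GT}.
Call a positive contraction $k\in\Z$ \emph{uniform} if its distribution under the trace of $\Z$ is Lebesgue measure on $[0,1]$.
Tensoring with such an element takes over the role of the faithful trace hypothesis in \cite{GT}.

\begin{maintheorem}\label{thm:Zero}
Let $A$ be an exact C*-algebra, let $\theta:A\to B$ be a nuclear cpc order zero map, and let $k\in\Z$ be uniform.
\begin{enumerate}
\item If $B$ is exact, then $\theta(\cdot)\otimes k:A\to B\otimes\Z$ has nuclear dimension zero.
\item For arbitrary $B$, the map $\theta(\cdot)\otimes 1\otimes k:A\to B\otimes C^*_r(\mathbb F_\infty)\otimes\Z$ has nuclear dimension zero.
\end{enumerate}
\end{maintheorem}

Several parts of our argument have well-known ancestors.
We pass from von Neumann algebras to convex combinations of order zero maps as Hirshberg, Kirchberg, and White do (\cite{HKW}; see \cite{BCW} for a refinement and \cite{CS} for the case of maps).
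Obtaining two colours from $k$ and $1-k$ is the method of \cite{BBSTWW}, which grew out of \cite{MS}.
Both devices are used in \cite{OAI}, as is a domination theorem of Gabe (\cite{Gabe20}).

The new ingredient is the treatment of the error left over by a convex combination.
This error is small only after applying $\id\otimes\tau:B\otimes\Z\to B$.
In \cite{OAI} it is controlled by rank estimates for all extended traces, followed by a comparison theory for a relative commutant.
We instead move it around by unitaries in $1\otimes\Z$ that are approximately free.
They commute with $B$ exactly, and on the error they behave like isometries with orthogonal ranges.
As a result, the traces, ideals, and Cuntz semigroup of $B$ never need to be analyzed.
Using freeness together with exactness to produce isometries is an idea from Haagerup's work on quasitraces (\cite{Haa}; see also \cite{HT}). The free unitaries are supplied by the selflessness of $\Z$ (\cite{Oz,Rob}).

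Our result falls short of a full analogue of \cite{BGSW} in two respects. We assume that the codomain, rather than just the map, is $\Z$-stable, and we do not know whether exactness of the codomain can be dropped (see Remark \ref{rem:Exact}).
We also do not address the general formula for the nuclear dimension of an extension.

Section \ref{sec:Prelim} records the results we quote.
In Section \ref{sec:Models} we construct finite dimensional models for a nuclear $^*$-homomorphism, and in Section \ref{sec:Spread} we merge them using free unitaries.
Theorems \ref{thm:Main} and \ref{thm:Zero} are proved in Section \ref{sec:Proof}.

\bigskip
\section{Preliminaries}
\label{sec:Prelim}

Tensor products of C*-algebras are minimal, and $D_\infty:=\ell^\infty(D)/c_0(D)$.
We write $\iota$ for the identity function on $[0,1]$.

\begin{definition}[\cite{WZ,TW}]
A cp map $\theta:A\to B$ has \emph{nuclear dimension} at most $d$ if, for each finite set $\F\subset A$ and $\eps>0$, there are finite dimensional C*-algebras $F^{(i)}$, cpc maps $\psi^{(i)}:A\to F^{(i)}$, and cpc order zero maps $\Phi^{(i)}:F^{(i)}\to B$, for $i=0,\dots,d$, with
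\begin{equation}
\Big\|\theta(a)-\sum_{i=0}^d\Phi^{(i)}\psi^{(i)}(a)\Big\|<\eps,\quad a\in\F.
\end{equation}
\end{definition}

By \cite{WZ0}, a cpc order zero map $\Phi:F\to D$ has the form $\Phi(x)=\hat\Phi(\iota\otimes x)$ for a $^*$-homomorphism $\hat\Phi:C_0((0,1])\otimes F\to D$. If $\Phi$ is nuclear, so is $\hat\Phi$ (\cite[Section 2]{Gabe17}).
For unital $F$, we have $\Phi(x)\Phi(y)=\Phi(1)\Phi(xy)$ and $\Phi(x)=\Phi(1)^{1/2}\pi(x)\Phi(1)^{1/2}$, where $\pi:F\to D^{**}$ is a $^*$-homomorphism.

For finite dimensional $F$, cpc order zero maps on $F$ lift along quotient maps, and approximately order zero cpc maps on $F$ are close to order zero ones (\cite[Section 2]{KW}).
We use the second fact in the following form.

\begin{lemma}\label{lem:Cut}
Let $F$ be finite dimensional, let $\Phi:F\to D$ be cpc order zero, and let $(e_\lambda)$ be a quasicentral approximate unit for an ideal $I\subseteq D$.
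Then the distance from $e_\lambda\Phi(\cdot)e_\lambda$ to the cpc order zero maps $F\to I$ tends to zero, as does the distance from $(1-e_\lambda)\Phi(\cdot)(1-e_\lambda)$ to the cpc order zero maps $F\to D$.
\end{lemma}

Quasicentral approximate units can be found in the convex hull of any approximate unit (\cite{Arv}).

\begin{theorem}[{\cite[Theorem 3.3]{Gabe20}}]\label{thm:Gabe}
Let $A$ be exact and let $\pi,\sigma:A\to M$ be nuclear $^*$-homomorphisms to a C*-algebra $M$.
Suppose that $\pi(a)$ lies in the closed ideal generated by $\sigma(a)$, for all $a\in A_+$.
Then $\pi$ is a point-norm limit of maps $\sum_{l=1}^K y_l^*\sigma(\cdot)y_l$ with $y_l\in M$.
\end{theorem}

The Jiang--Su algebra $\Z$ is simple, unital, and nuclear, with a unique tracial state $\tau$.
We need the following properties of it.

\begin{theorem}\label{thm:Z}\leavevmode
\begin{enumerate}
\item \textup{(\cite{JS})} There are unital $^*$-homomorphisms $\beta_n:\Z\otimes\Z\to\Z$ with $\beta_n(z\otimes 1)\to z$ for all $z\in\Z$.
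\item \textup{(\cite{Ror})} $\Z$ contains uniform elements. It has strict comparison: if $a,b\in M_L(\Z)_+$ and $d_\tau(a)<d_\tau(b)$, then $a\precsim b$.
\item \textup{(\cite[Section 1]{ABPP})} $C([0,1],\Z)$ has stable rank one.
\item \textup{(\cite{Rob}, building on \cite{Oz})} $\Z$ is selfless. In particular, the diagonal embedding of $\Z$ into some norm ultrapower $\Z_\omega$ extends to a $^*$-homomorphism on the tracial reduced free product $\Z * C^*_r(\mathbb F_\infty)$.
\end{enumerate}
\end{theorem}

\begin{theorem}[\cite{CiE}; see also \cite{RS}]\label{thm:CE}
Let $a,b$ be positive contractions in a unital C*-algebra of stable rank one, and let $r>0$.
Suppose that $(a-s-r)_+\precsim(b-s)_+$ and $(b-s-r)_+\precsim(a-s)_+$ for all $s\geq0$.
Then $\inf_u\|uau^*-b\|\leq 8r$, where $u$ ranges over the unitaries.
\end{theorem}

We also use standard von Neumann algebra theory (\cite{Tak}), including Connes's theorem that injective von Neumann algebras with separable predual are hyperfinite (\cite{Con}).

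\bigskip
\section{Finite dimensional models}
\label{sec:Models}

A model for $\pi$ is a one-coloured map that sits approximately inside a finite multiple of $\pi$.
Its defect measures how much of the first copy of $\pi$ is left empty, and how much of the other copies is used.

\begin{definition}\label{def:Model}
Let $\pi:A\to M$ be a unital $^*$-homomorphism between unital C*-algebras, let $\F\subset A$ be finite, and let $\eps>0$.
An \emph{$(\F,\eps)$-model} for $\pi$ consists of a finite dimensional C*-algebra $F$, a cpc map $\psi:A\to F$, a cpc order zero map $\Phi:F\to M$, and elements $x_0,\dots,x_K\in M$ with $\|x_0\|\leq1$, such that for $a,b\in\F$,
\begin{align}
\label{eq:M1}
\|\psi(a)\psi(b)-\psi(1)\psi(ab)\|&<\eps,\\
\label{eq:M2}
\Big\|\Phi\psi(a)-\sum_{l=0}^K x_l^*\pi(a)x_l\Big\|&<\eps.
\end{align}
Its \emph{defect} is the positive element
\begin{equation}
\Delta:=1-x_0x_0^*+\sum_{l=1}^K x_lx_l^*.
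\end{equation}
When $M$ is a von Neumann algebra, we say that $\pi$ has \emph{small models} if, for all $\F$ and $\eps$ and every normal positive functional $\rho$ on $M$, there is an $(\F,\eps)$-model with $\rho(\Delta)<\eps$.
\end{definition}

Throughout, we may and do assume that $\F$ consists of contractions and contains $1$. We write $\F^2$ for the set of products of two elements of $\F$.

\begin{lemma}\label{lem:Finite}
Let $N$ be a finite injective von Neumann algebra with separable predual.
Then every unital $^*$-homomorphism $\pi:A\to N$ has small models.
\end{lemma}

\begin{proof}
Fix $\F$, $\eps$, and $\rho$. Fix also a faithful normal tracial state on $N$, and an increasing sequence of unital finite dimensional subalgebras $F_n$ with weakly dense union.
We claim that there are unital finite dimensional subalgebras $G_n\subseteq N$ and maps
\begin{equation}
T_n(x)=\frac1{K_n}\sum_{l=1}^{K_n}u_{n,l}^*xu_{n,l},\quad u_{n,l}\in F_n'\cap N\text{ unitary},
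\end{equation}
such that $T_n\pi(a)$ is within $1/n$ of $G_n$ in norm, for $a\in\F^2$.
To see this, let $p_i$ be the minimal central projections of $F_n$ and write $p_iNp_i=p_iF_n\otimes N_i$.
Averaging over the unitaries $\sum_i\pm p_i$ maps $N$ into $\bigoplus_ip_iNp_i$.
Dixmier's approximation theorem, applied to the finitely many matrix entries in the algebras $N_i$, then brings our elements close to $\bigoplus_ip_iF_n\otimes Z(N_i)$.
Finite subsets of this last algebra can be approximated in norm from finite dimensional subalgebras, which proves the claim.

As $T_n$ fixes $F_n$ and contracts the trace norm $\|\cdot\|_2$, we have $\|T_n(x)-x\|_2\to0$ for all $x\in N$.
Let $\psi_n:A\to G_n$ be $T_n\pi$ followed by a conditional expectation onto $G_n$.
For $a\in\F^2$ we get $\|\psi_n(a)-T_n\pi(a)\|\leq2/n$, and hence $\|\psi_n(a)-\pi(a)\|_2\to0$.
It follows that $\|\psi_n(a)\psi_n(b)-\psi_n(ab)\|_2\to0$ for $a,b\in\F$.

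The bounded $\|\cdot\|_2$-null sequences form ideals in $\prod_nG_n$ and in $\ell^\infty(N)$.
Given $\eta>0$, quasicentral approximate units for these ideals provide positive contractions $h_n\in G_n$ and $d_n\in N$ with $\|1-h_n\|_2\to0$ and $\|d_n\|_2\to0$, and with the following properties for all $n$.
The elements $h_n$, $d_n^{1/2}$, and $(1-d_n)^{1/2}$ commute with $\psi_n(\F^2)$ up to $\eta$, and for $a,b\in\F$,
\begin{equation}
\|h_n(\psi_n(a)\psi_n(b)-\psi_n(ab))\|<\eta,\quad
\|(1-d_n)^{1/2}(\psi_n(a)-\pi(a))\|<\eta.
\end{equation}
Let $\Phi$ be the inclusion of $F:=G_n$, and put
\begin{equation}
\psi:=h_n\psi_n(\cdot)h_n,\quad x_0:=(1-d_n)^{1/2}h_n,\quad x_l:=K_n^{-1/2}u_{n,l}d_n^{1/2}h_n.
\end{equation}
Both $\psi(a)\psi(b)$ and $\psi(1)\psi(ab)$ equal $h_n^4\psi_n(ab)$ up to $O(\eta)$.
Moreover,
\begin{equation}
\sum_{l=0}^{K_n}x_l^*\pi(a)x_l=h_n\big((1-d_n)^{1/2}\pi(a)(1-d_n)^{1/2}+d_n^{1/2}T_n\pi(a)d_n^{1/2}\big)h_n,
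\end{equation}
which is within $3\eta+2/n$ of $\psi(a)$.
So for small $\eta$ and all large $n$ we have an $(\F,\eps)$-model.
The defects have norm at most $2$ and trace tending to zero, so their values under $\rho$ tend to zero.
\end{proof}

\begin{lemma}\label{lem:Semifinite}
Lemma \ref{lem:Finite} holds with ``semifinite'' in place of ``finite''.
\end{lemma}

\begin{proof}
Fix $\F$, $\eps$, $\rho$, and $\eta>0$.
The projections that are finite for a faithful normal semifinite trace increase to $1$, and form an approximate unit for the closed ideal they generate.
So there is a convex combination $g$ of them which commutes with $\pi(\F^2)$ up to $\eta$ and has $\rho(1-g^2)<\eta$.
Its support projection $e$ has finite trace.

Apply Lemma \ref{lem:Finite} to the identity map of $eNe$. We get a $(g\pi(\F^2)g,\eta)$-model $(F,\psi',\Phi,x_0,\dots,x_K)$ whose defect $\Delta'$ satisfies $\rho(g\Delta'g)<\eta$.
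Put $\psi(a):=\psi'(g\pi(a)g)$.
Both $\psi(a)\psi(b)$ and $\psi(1)\psi(ab)$ equal $\psi'(e)\psi'(g^3\pi(ab)g)$ up to $O(\eta)$.
Hence $(F,\psi,\Phi,gx_0,\dots,gx_K)$ is an $(\F,\eps)$-model for $\pi$ when $\eta$ is small.
Its defect is $1-g^2+g\Delta'g$, on which $\rho$ is less than $2\eta$.
\end{proof}

A nuclear representation need not generate an injective von Neumann algebra.
The next proof isolates the part that does, and trades the remainder for a representation with values in a type I algebra.

\begin{proposition}\label{prop:VN}
Let $A$ be unital and exact, and let $M$ be a von Neumann algebra with separable predual.
Then every unital nuclear $^*$-homomorphism $\pi:A\to M$ has small models.
\end{proposition}

\begin{proof}
Let $N$ be the von Neumann algebra generated by $\pi(A)$ and the centre $Z(M)$.
Let $p$ be the supremum of the projections in $N$ that are finite in $M$. It is central in $N$.
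The direct sum of models for the compressions of $\pi$ to $pMp$ and $(1-p)M(1-p)$ is a model for $\pi$, and the defects add.
We may therefore assume that $p=1$ or $p=0$.

\emph{Suppose that $p=1$.}
Then $M$ has a faithful normal semifinite trace $\Tr$.
Every finite projection of $M$ is a sum of central cut-downs of finite trace. Since $Z(M)\subseteq N$, the trace $\Tr$ is semifinite on $N$.
So there is a conditional expectation $M\to N$, and $\pi$ is nuclear as a map into $N$.

Represent $N$ normally and faithfully on $\Hil$.
By \cite[Theorem 3.8.5]{BO}, the product map of $\pi$ and $N'$ is continuous on $A\otimes N'$.
As $Z(M)$ is central in $N'$, we obtain a $^*$-homomorphism $A\otimes Z(M)\otimes N'\to B(\Hil)$.
Extend it to a ucp map on $A\otimes Z(M)\otimes B(\Hil)$.
By the multiplicative domain argument, the restriction of this map to $B(\Hil)$ is a conditional expectation onto $N'$.
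Thus $N'$, and hence $N$, is injective, and Lemma \ref{lem:Semifinite} applies.

\emph{Suppose that $p=0$.}
Since $Z(M)\subseteq N$, every nonzero projection of $N$ is properly infinite in $M$.
In particular $M$ is properly infinite, so it contains two commuting unital copies of $B(\ell^2)$.
The first generates, together with $Z(M)$, a type I algebra $P\cong Z(M)\,\overline\otimes\,B(\ell^2)$.
The second provides isometries $s_1,s_2,\ldots\in P'\cap M$ with orthogonal ranges.
Represent $M$ with infinite multiplicity on a separable Hilbert space. Then $Z(M)'$ contains $M$ and is isomorphic to $P$ over $Z(M)$.
This gives a normal unital embedding $j:M\to P$ which fixes $Z(M)$.
Set $\sigma:=j\pi$, a nuclear $^*$-homomorphism.

If $e\in N$ is a nonzero projection, then $e$ and $j(e)$ are properly infinite in $M$ and have the same central support, so they are equivalent.
Applying this to spectral projections, we see that $\pi(a)$ and $\sigma(a)$ generate the same norm-closed ideal of $M$, for all $a\in A_+$.
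Thus Theorem \ref{thm:Gabe} applies in both directions.

Fix $\F$, $\eps$, $\rho$, and $\eta\in(0,1)$.
One direction gives $t_1,\dots,t_K\in M$ with $\|\sigma(a)-\sum_lt_l^*\pi(a)t_l\|<\eta$ for $a\in\F$.
In the other direction, note that $\sum_ly_l^*\sigma(\cdot)y_l=V^*\sigma(\cdot)V$ for $V=\sum_ls_ly_l$.
After normalizing, we find that $\pi$ is a point-norm limit of maps $V^*\sigma(\cdot)V$ with $V$ an isometry.
Expanding $|\sigma(a)V-V\pi(a)|^2$ shows that we can choose $V$ with $\|\sigma(a)V-V\pi(a)\|<\eta$ for $a\in\F\cup\F^*$. In particular, $\|[VV^*,\sigma(a)]\|<2\eta$ for $a\in\F$.
Define
\begin{equation}
y_0:=V^*,\qquad y_l:=t_ls_i(1-VV^*),\quad l=1,\dots,K.
\end{equation}
Since $s_is_i^*\to0$ weakly, we can take $i$ so large that $\sum_{l\geq1}\rho(y_ly_l^*)<\eta$.
We have $y_0y_0^*=1$ and
\begin{equation}\label{eq:SigmaPi}
\Big\|\sigma(a)-\sum_{l=0}^Ky_l^*\pi(a)y_l\Big\|<4\eta,\quad a\in\F.
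\end{equation}

By Lemma \ref{lem:Semifinite}, $\sigma:A\to P$ has an $(\F,\eta)$-model $(F,\psi,\Phi,(x_m)_m)$ whose defect $\Delta'$ satisfies $\sum_{l\geq0}\rho(y_l\Delta'y_l^*)<\eta$.
Taking $a=1$ in \eqref{eq:M2} gives $\|\sum_mx_m^*x_m\|\leq2$.
By \eqref{eq:SigmaPi}, the data $F,\psi,\Phi$ and the elements $y_lx_m$, with $y_0x_0$ listed first, form an $(\F,9\eta)$-model for $\pi$.
Its defect is at most
\begin{equation}
\sum_{l\geq0}y_l\Delta'y_l^*+\sum_{l\geq1}y_ly_l^*,
\end{equation}
on which $\rho$ is less than $2\eta$.
\end{proof}

We now return to C*-algebras.

\begin{corollary}\label{cor:Convex}
Let $A$ be separable, unital, and exact, and let $\varphi:A\to B$ be a unital nuclear $^*$-homomorphism.
For every finite $\F\subset A$ and all $\eps,\eta>0$, there are finitely many $(\F,\eps)$-models for $\varphi$ whose defects $\Delta_j$ have a convex combination with $\|\sum_j\lambda_j\Delta_j\|<\eta$.
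\end{corollary}

\begin{proof}
The map $\varphi$ is nuclear into some separable subalgebra of $B$, so we may assume that $B$ is separable.
If the conclusion fails, the convex hull of the defects misses the open convex set of self-adjoint elements with spectrum in $(-\infty,\eta)$.
By the Hahn--Banach theorem, there is then a state $\rho$ on $B$ with $\rho(\Delta)\geq\eta$ for every $(\F,\eps)$-model.

Let $\pi_\rho$ be the GNS representation, and regard $\rho$ as a normal state on $M:=\pi_\rho(B)''$.
By Proposition \ref{prop:VN}, $\pi_\rho\varphi$ has an $(\F,\eps)$-model $(F,\psi,\Phi,(x_l)_l)$ with $\rho(\Delta)<\eta$.
Let $S\subseteq\ell^\infty(B)$ be the C*-algebra of sequences whose image under $\pi_\rho$ converges $^*$-strongly.
The limit map $q:S\to M$ is surjective, by Kaplansky's density theorem.
Lift $\Phi$ to a cpc order zero map $\tilde\Phi:F\to S$, and lift each $x_l$ to some $\tilde x_l\in S$, with $\|\tilde x_0\|\leq1$.

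Let $e$ run through a quasicentral approximate unit of $\ker q$. For $a\in\F$, the norm of
\begin{equation}
(1-e)\Big(\tilde\Phi\psi(a)-\sum_l\tilde x_l^*\varphi(a)\tilde x_l\Big)(1-e)
\end{equation}
converges to the norm of its image in $M$, which is less than $\eps$.
By Lemma \ref{lem:Cut}, for suitable $e$ there is a cpc order zero map $\Phi':F\to S$ such that $(F,\psi,\Phi',(\tilde x_l(1-e))_l)$ is an $(\F,\eps)$-model for $\varphi:A\to S$.
Its defect is a lift of $\Delta$.
Evaluating at a late coordinate gives an $(\F,\eps)$-model in $B$ whose defect has value less than $\eta$ under $\rho$, a contradiction.
\end{proof}

\bigskip
\section{Spreading out small elements}
\label{sec:Spread}

Let $B\subseteq D$ be a unital inclusion with a conditional expectation $E:D\to B$.
For $x=(x_1,\dots,x_K)$ and $v=(v_1,\dots,v_K)$ in $D^K$, write
\begin{equation}
\|x\|_c:=\Big\|\sum_lx_l^*x_l\Big\|^{1/2},\quad
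\|x\|_E:=\Big\|\sum_lE(x_lx_l^*)\Big\|^{1/2},\quad
v\cdot x:=\sum_lv_lx_l.
\end{equation}

\begin{definition}\label{def:Spread}
The expectation $E$ is \emph{spreading} if the following hold.
\begin{enumerate}
\item There is a positive contraction $k_0\in D\cap B'$ with $E(f(k_0))=\big(\int_0^1f\big)1$ for all $f\in C([0,1])$.
\item Given $K$, a finite set $X\subset D^K$, a finite set $Y$ of contractions in $D$, and $\eps>0$, there is a tuple $v$ of $K$ unitaries in $D\cap B'$ such that, for $x,x'\in X$ and $y\in Y$,
\begin{multline}\label{eq:Spread}
\Big\|(v\cdot x)^*y(v\cdot x')-\sum_lx_l^*E(y)x_l'\Big\|\\
\leq\|x\|_c\|x'\|_E+\|x\|_E\|x'\|_c+2\|x\|_E\|x'\|_E+\eps.
\end{multline}
\end{enumerate}
\end{definition}

It is essential that the estimate does not depend on $K$.

\begin{lemma}\label{lem:Examples}
The following expectations, induced by the canonical traces, are spreading.
\begin{enumerate}
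\item $B\otimes C^*_r(\mathbb F_\infty)\to B$, for any unital $B$.
\item $B\otimes\Z\to B$, for $B$ unital and exact.
\item $\prod_n(B_n\otimes\Z)/\bigoplus_n(B_n\otimes\Z)\to\prod_nB_n/\bigoplus_nB_n$, for $B_n$ unital and exact.
\end{enumerate}
\end{lemma}

\begin{proof}
For $k_0$ we take a suitable function of one generator in (i), and a uniform element of $\Z$ in (ii) and (iii).

We first prove \eqref{eq:Spread}, with $\eps=0$, for genuinely free unitaries.
Let $C$ be a unital C*-algebra with a faithful tracial state $\tau$, and let $E:=\id_B\otimes\tau$.
Let $v_1,\dots,v_K$ be the generators of $\mathbb F_K$ in the reduced free product $C*C^*_r(\mathbb F_K)$.
This algebra acts on the Hilbert space spanned by the reduced words whose letters are vectors in $L^2(C)\ominus\mathbb C1$ or nonzero powers of the $v_l$.
Let $P$ be the projection onto the span of the words (including the empty one) that do not begin with a letter from $L^2(C)\ominus\mathbb C1$.
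Let $Q_l\leq P$ be the projection onto the span of the words that begin with a negative power of $v_l$.
Representing $B$ faithfully and suppressing tensor signs, we have
\begin{equation}\label{eq:Compress}
PyP=E(y)P,\quad y\in B\otimes C.
\end{equation}
The $Q_l$ are pairwise orthogonal.
The partial isometry $S_l:=v_l(1-Q_l)$ maps into the span of the words beginning with a positive power of $v_l$, so the $S_l$ have orthogonal ranges under $P$.

For $x\in(B\otimes C)^K$, write $v\cdot x=t_1+t_2$, where $t_1:=\sum_lS_lx_l$ and $t_2:=\sum_lv_lQ_lx_l$.
Then $\|t_1\|\leq\|x\|_c$. By \eqref{eq:Compress},
\begin{equation}
t_2t_2^*=\sum_lE(x_lx_l^*)\,v_lQ_lv_l^*\leq\|x\|_E^2.
\end{equation}
Decompose $v\cdot x'=t_1'+t_2'$ in the same way. For a contraction $y\in B\otimes C$, \eqref{eq:Compress} gives
\begin{equation}
t_1^*yt_1'=\sum_lx_l^*E(y)x_l'-\sum_l(Q_lx_l)^*E(y)(Q_lx_l').
\end{equation}
The column $W=(Q_lx_l)_l$ satisfies $WW^*=\mathrm{diag}(E(x_lx_l^*)Q_l)$, so $\|W\|\leq\|x\|_E$.
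Hence the last sum has norm at most $\|x\|_E\|x'\|_E$.
Adding the three terms that involve $t_2$ or $t_2'$ yields \eqref{eq:Spread}.

(i): After a small perturbation, all the given elements lie in $B\otimes C^*_r(\mathbb F_n)$ for some $n$. Let $v$ consist of the next $K$ generators.

(ii): Since $B$ is exact, the natural map $B\otimes\ell^\infty(\Z)\to\ell^\infty(B\otimes\Z)$ descends to a $^*$-homomorphism $B\otimes\Z_\omega\to(B\otimes\Z)_\omega$.
By Theorem \ref{thm:Z}(iv), the diagonal embedding of $B\otimes\Z$ therefore extends to a $^*$-homomorphism
\begin{equation}
B\otimes(\Z*C^*_r(\mathbb F_K))\to(B\otimes\Z)_\omega
\end{equation}
taking each $v_l$ into $1\otimes\Z_\omega$.
Represent these images by families of unitaries in $\Z$. As $^*$-homomorphisms are contractive, \eqref{eq:Spread} holds in a suitable coordinate.

(iii): Lift the given elements, and apply (ii) in the $n$-th coordinate with tolerance $1/n$.
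\end{proof}

\begin{remark}\label{rem:Exact}
Part (ii) is the only source of the exactness hypothesis on the codomain in our theorems.
It fails for any unital $B$ that has a quasitrace but no tracial state.
Indeed, such an algebra contains tuples with $\sum_lx_l^*x_l=1$ and $\|x\|_E$ arbitrarily small (\cite{Haa}).
Applying \eqref{eq:Spread} to $(x,0)$ and $(0,x)$ would show that $B\otimes\Z$ is properly infinite.
But the quasitrace extends to $B\otimes\Z$, because $\Z$ embeds unitally in a UHF algebra.
\end{remark}

A spreading expectation lets us merge a convex combination of models into a single one, with a single element in place of $x_0,\dots,x_K$.

\begin{proposition}\label{prop:Merge}
Let $A$ be separable, unital, and exact, let $\varphi:A\to B$ be a unital nuclear $^*$-homomorphism, and let $E:D\to B$ be spreading.
For every finite $\F\subset A$ and $\eps>0$, there are a finite dimensional C*-algebra $F$, a cpc map $\psi:A\to F$ satisfying \eqref{eq:M1}, a cpc order zero map $\Phi:F\to D$, and $w\in D$, such that
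\begin{equation}
\|E(ww^*)-1\|<\eps\quad\text{and}\quad\|\Phi\psi(a)-w^*\varphi(a)w\|<\eps,\quad a\in\F.
\end{equation}
\end{proposition}

\begin{proof}
Fix a small $\gamma\in(0,1/4)$ with $\gamma<\eps/2$.
Let $s:=f(k_0)$, where $f\geq0$ is supported in $[0,\gamma]$ and $\int f^2=1$. Then $E(bs^2)=b$ for $b\in B$.
Next, choose $\eta\in(0,\gamma)$ with $\|s\|^2(3\sqrt\eta+3\eta)<\gamma$.

Corollary \ref{cor:Convex} gives $(\F,\gamma)$-models $(F_j,\psi_j,\Phi_j,(x_{j,l})_l)$ with $\|\sum_j\lambda_j\Delta_j\|<\eta$.
Choose continuous functions $0\leq f_j\leq1$ with disjoint supports in $[2\gamma,1]$, such that $\mu_j:=\int f_j^2\leq\lambda_j$ and $\sum_j\mu_j\geq1-3\gamma$.
The elements $z_j:=f_j(k_0)$ commute with $B$, and are orthogonal to each other and to $s$.
Put
\begin{equation}
F:=\bigoplus_jF_j,\quad\psi:=\bigoplus_j\psi_j,\quad\Phi:=\sum_j\Phi_j(\cdot)z_j^2,\quad x_0:=\sum_jx_{j,0}z_j,
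\end{equation}
and let $x=(x_1,\dots,x_K)$ list the elements $x_{j,l}z_j$ with $l\geq1$.
By orthogonality, $\Phi$ is cpc order zero, $\psi$ satisfies \eqref{eq:M1}, and
\begin{equation}\label{eq:Merged}
\Big\|\Phi\psi(a)-x_0^*\varphi(a)x_0-\sum_{l=1}^Kx_l^*\varphi(a)x_l\Big\|<\gamma,\quad a\in\F.
\end{equation}
The case $a=1$ shows that $\|x\|_c^2\leq2$. From the bound on the defects we get
\begin{equation}\label{eq:SmallE}
\|x\|_E^2\leq\eta\quad\text{and}\quad\|1-E(x_0x_0^*)\|\leq3\gamma+\eta.
\end{equation}

Apply Definition \ref{def:Spread}(ii) to $X=\{x\}$ and $Y=\|s\|^{-2}\varphi(\F)s^2$, with tolerance $\eta$, and set $t:=s(v\cdot x)$.
By the choice of $\eta$,
\begin{equation}
\Big\|t^*\varphi(a)t-\sum_{l=1}^Kx_l^*\varphi(a)x_l\Big\|<\gamma,\quad a\in\F.
\end{equation}
Let $w:=x_0+t$.
Since $z_js=0$, we have $x_0^*\varphi(A)t=0$. So \eqref{eq:Merged} gives $\|\Phi\psi(a)-w^*\varphi(a)w\|<2\gamma$ for $a\in\F$. In particular, $\|w\|^2\leq2$.

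Finally, let $0\leq g_0\leq1$ be continuous, equal to $0$ on $[0,\gamma]$ and to $1$ on $[2\gamma,1]$, and put $g:=g_0(k_0)$.
Then $gw=x_0$ and $E((1-g)^2)\leq2\gamma$.
The Cauchy--Schwarz inequality for $E$ gives
\begin{equation}
\|E(ww^*)-E(x_0x_0^*)\|\leq2\|w\|^2\sqrt{2\gamma}.
\end{equation}
Together with \eqref{eq:SmallE}, this shows that $\|E(ww^*)-1\|<\eps$ when $\gamma$ is small enough.
\end{proof}

\bigskip
\section{Proof of the theorems}
\label{sec:Proof}

Two steps remain. We must pass from $w^*\varphi(\cdot)w$ to $ww^*\varphi(\cdot)$, and then remove the weight $ww^*$.
The next two lemmas handle these in turn.
Call a map $A\to D_\infty$ \emph{one-coloured} if it is induced by a sequence $\Phi_n\psi_n$, with $\psi_n:A\to F_n$ cpc, $\Phi_n:F_n\to D$ cpc order zero, and $F_n$ finite dimensional.

\begin{lemma}\label{lem:Transport}
Let $A$ and $D$ be unital, let $\varphi:A\to D_\infty$ be a unital $^*$-homomorphism, and let $w\in D_\infty$.
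Suppose that $\theta:=w^*\varphi(\cdot)w$ is one-coloured and that $\theta(a)\theta(b)=\theta(1)\theta(ab)$ for all $a,b\in A$.
Then $H:=ww^*$ is a positive contraction commuting with $\varphi(A)$, and $H\varphi(\cdot)$ is a norm limit of one-coloured maps.
\end{lemma}

\begin{proof}
The element $w^*w=\theta(1)$ is a contraction, and it commutes with $\theta(A)$.
For $y:=\varphi(a)w\theta(1)-w\theta(a)$, each of the four terms of $y^*y$ is $\pm\theta(1)^2\theta(a^*a)$, and they cancel.
Hence $0=yw^*=\varphi(a)H^2-H\varphi(a)H$.
Taking adjoints, we see that $H^2$, and so $H$, commutes with $\varphi(A)$.

Let $\Phi_n\psi_n$ induce $\theta$, and fix $\delta\in(0,1)$.
Let $p_n\in F_n$ be the spectral projection of $\psi_n(1)$ for $[\delta,1]$.
Define $\psi_n':=p_n\psi_n(\cdot)p_n$, and define a cpc order zero map on $p_nF_np_n$ by $\Phi_n'(x):=\hat\Phi_n((\iota-\delta)_+\otimes x)$.
By the Schwarz inequality,
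\begin{equation}\label{eq:Truncate}
\|\Phi_n'\psi_n'-\Phi_n\psi_n\|\leq\delta+2\sqrt\delta.
\end{equation}
Let $g(t):=\max(t,\delta^2)^{-1/2}$ and $f(t):=tg(t)^2$, so that $f=1$ on $[\delta^2,1]$.
Computing in $C_0((0,1],F_n)$ shows that $f(\Phi_n\psi_n(1))$ acts as a unit on the range of $\Phi_n'$.

The contraction $r:=wg(w^*w)$ satisfies $r^*r=f(\theta(1))$.
Lift it to contractions $r_n\in D$, so that $\eta_n:=\|r_n^*r_n-f(\Phi_n\psi_n(1))\|\to0$.
With $b_n:=\Phi_n'(p_n)^{1/2}$, we have
\begin{equation}
(1-\eta_n)b_n^2\leq|r_nb_n|^2\leq b_n^2.
\end{equation}
So for large $n$, the range of $\Phi_n'$ lies in the hereditary subalgebra generated by $|r_nb_n|$.
If $r_nb_n=u_n|r_nb_n|$ is the polar decomposition in $D^{**}$, it follows that $\Phi_n'':=u_n\Phi_n'(\cdot)u_n^*$ is a cpc order zero map into $D$.
Also, $\|u_nb_n-r_nb_n\|\leq\|b_n-|r_nb_n|\|\leq\sqrt{\eta_n}$.
Since $\Phi_n'=b_n\pi_n(\cdot)b_n$ for a $^*$-homomorphism $\pi_n$, we get
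\begin{equation}
\|\Phi_n''-r_n\Phi_n'(\cdot)r_n^*\|\leq2\sqrt{\eta_n}.
\end{equation}
By \eqref{eq:Truncate}, the one-coloured map induced by $\Phi_n''\psi_n'$ is within $\delta+2\sqrt\delta$ of $r\theta(\cdot)r^*=Hf(H)\varphi(\cdot)$. This map is within $\delta^2$ of $H\varphi(\cdot)$.
\end{proof}

\begin{lemma}\label{lem:Absorb}
Let $k\in\Z$ be uniform, let $L\geq2$, and put
\[ C_L:=\{f\in C([0,1],M_L):f(0)\in\mathbb C1\}. \]
There is a unitary $u\in C_L\otimes\Z$ such that
\begin{equation}
\|u(1\otimes k)u^*-(1-\iota e_{11})\otimes k\|\leq34/L.
\end{equation}
\end{lemma}

\begin{proof}
Regard $a:=1\otimes k$ and $b:=(1-\iota e_{11})\otimes k$ as elements of $C([0,1],M_L\otimes\Z)$, which has stable rank one by Theorem \ref{thm:Z}(iii).
They commute and $b\leq a$, so $(b-s)_+\leq(a-s)_+$ for $s\geq0$.
Put $r:=2/L$. If $s+r<1$, then $L(1-s-r)<(L-1)(1-s)$, and strict comparison in $\Z$ gives
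\begin{equation}
(a-s-r)_+\precsim(1-e_{11})\otimes(k-s)_+\leq(b-s)_+.
\end{equation}
If $s+r\geq1$, the left-hand side is zero.
By Theorem \ref{thm:CE}, there is a path of unitaries $u'$ with $\|u'au'^*-b\|\leq17/L$.
As $b(0)=a$, the unitary $u'(0)$ commutes with $a$ up to $17/L$.
So we may take $u(t):=u'(t)u'(0)^*$, which has $u(0)=1$.
\end{proof}

\begin{theorem}\label{thm:Core}
Let $A$ be separable, unital, and exact, let $\varphi:A\to B$ be a unital nuclear $^*$-homomorphism, let $E:D\to B$ be spreading, and let $k\in\Z$ be uniform.
Then $\varphi(\cdot)\otimes k:A\to D\otimes\Z$ has nuclear dimension zero.
\end{theorem}

\begin{proof}
Apply Proposition \ref{prop:Merge} to increasing finite sets with dense union in the unit ball of $A$, with tolerances tending to zero.
This produces $w\in D_\infty$ such that $\theta:=w^*\varphi(\cdot)w$ is one-coloured.
By \eqref{eq:M1} and the identity $\Phi(x)\Phi(y)=\Phi(1)\Phi(xy)$, we have $\theta(a)\theta(b)=\theta(1)\theta(ab)$.
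So Lemma \ref{lem:Transport} applies, and $H=ww^*$ belongs to $C:=D_\infty\cap\varphi(A)'$.
Moreover, $d:=1-H$ lifts to positive contractions $d_n\in D$ with $\|E(d_n)\|\to0$.

Fix $L\geq2$.
For each $n$, apply Definition \ref{def:Spread}(ii), with $Y=\{1\}$ and tolerance $1/n$, to the $L$ tuples in $D^L$ that have $d_n$ in one place and zeros elsewhere.
We obtain unitaries $v_1,\dots,v_L\in C$ with
\begin{equation}
dv_l^*v_md=0,\quad l\neq m.
\end{equation}
Multiplying them on the left by $v_1^*$, we may assume that $v_1=1$.
Then
\begin{equation}
\kappa(fe_{lm}):=v_lf(d)v_m^*,\quad f\in C_0((0,1]),
\end{equation}
defines a unital $^*$-homomorphism $\kappa:C_L\to C$ with $\kappa(1-\iota e_{11})=H$.
Let $U\in C\otimes\Z$ be the image under $\kappa\otimes\id$ of the unitary from Lemma \ref{lem:Absorb}.
It commutes with $\varphi(A)\otimes1$, and therefore
\begin{equation}\label{eq:Final}
\|\varphi(a)\otimes k-U^*(H\varphi(a)\otimes k)U\|\leq34\|a\|/L,\quad a\in A.
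\end{equation}

Since $\Z$ is nuclear, there is a canonical $^*$-homomorphism $D_\infty\otimes\Z\to(D\otimes\Z)_\infty$. Lift the image of $U$ to unitaries $U_n\in D\otimes\Z$.
By Lemma \ref{lem:Transport}, there is a one-coloured map, induced by $\Phi_n\psi_n$ say, within $1/L$ of $H\varphi(\cdot)$.
The maps $U_n^*(\Phi_n(\cdot)\otimes k)U_n$ are cpc order zero, and by \eqref{eq:Final},
\begin{equation}
\limsup_{n\to\infty}\|\varphi(a)\otimes k-U_n^*(\Phi_n\psi_n(a)\otimes k)U_n\|\leq35\|a\|/L,\quad a\in A.
\end{equation}
Given a finite set and a tolerance, we choose first $L$ and then $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Zero}]
Since cpc maps into finite dimensional algebras extend from subalgebras, we may assume that $A$ is separable.
Let $\varphi:(C_0((0,1])\otimes A)^\sim\to B^\sim$ be the unitization of $\hat\theta$.
It is a unital nuclear $^*$-homomorphism with separable exact domain, and $\theta(a)=\varphi(\iota\otimes a)$.
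Let $R:=\Z$ in case (i) and $R:=C^*_r(\mathbb F_\infty)$ in case (ii).
By Lemma \ref{lem:Examples} and Theorem \ref{thm:Core}, the map
\begin{equation}
\theta(\cdot)\otimes1\otimes k:A\to B^\sim\otimes R\otimes\Z
\end{equation}
has nuclear dimension zero.
Its range lies in the ideal $B\otimes R\otimes\Z$, and Lemma \ref{lem:Cut} moves the approximations into this ideal.
This proves (ii).
For (i), compose with $\id_B\otimes\beta_n$, where $\beta_n:\Z\otimes\Z\to\Z$ are $^*$-homomorphisms with $\beta_n(1\otimes k)\to k$. These exist by Theorem \ref{thm:Z}(i).
\end{proof}

We can now finish the proof of the main result, recalled here.

\begin{theoremA}
Let $A$ be an exact C*-algebra. Let $B$ be either an exact $\Z$-stable C*-algebra, or of the form $\prod_n B_n/\bigoplus_n B_n$ with each $B_n$ exact and $\Z$-stable.
Then every nuclear $^*$-homomorphism $\varphi:A\to B$ satisfies $\nd\varphi\leq 1$.
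\end{theoremA}

\begin{proof}[Proof of Theorem \ref{thm:Main}]
Fix a uniform element $k\in\Z$, and note that $1-k$ is uniform too.

Suppose first that $B$ is exact and $\Z$-stable.
By Theorem \ref{thm:Zero}(i),
\begin{equation}
\varphi(\cdot)\otimes1=\varphi(\cdot)\otimes k+\varphi(\cdot)\otimes(1-k):A\to B\otimes\Z
\end{equation}
has nuclear dimension at most one.
By $\Z$-stability and Theorem \ref{thm:Z}(i), there are $^*$-homomorphisms $\gamma_m:B\otimes\Z\to B$ with $\gamma_m(b\otimes1)\to b$ for all $b\in B$.
Composing the approximations with these shows that $\nd\varphi\leq1$.

Now let $B=\prod_nB_n/\bigoplus_nB_n$. As before, we may assume that $A$ is separable.
Extend $\varphi$ to a unital nuclear $^*$-homomorphism $A^\sim\to\prod_nB_n^\sim/\bigoplus_nB_n^\sim$.
Apply Theorem \ref{thm:Core} to the expectation in Lemma \ref{lem:Examples}(iii), once with $k$ and once with $1-k$.
Since $\Z$ is nuclear, we can map the resulting approximations into $\prod_n(B_n^\sim\otimes\Z\otimes\Z)/\bigoplus_n(B_n^\sim\otimes\Z\otimes\Z)$.
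Cutting down to an ideal with Lemma \ref{lem:Cut}, we find that
\begin{equation}
\varphi(\cdot)\otimes1\otimes1:A\to\prod_n(B_n\otimes\Z\otimes\Z)\Big/\bigoplus_n(B_n\otimes\Z\otimes\Z)
\end{equation}
has nuclear dimension at most one.
Given a finite set $\F\subset A$, lift $\varphi(a)$ to a sequence $(b_{a,n})_n$ for each $a\in\F$.
Choose $^*$-homomorphisms $\gamma_n:B_n\otimes\Z\otimes\Z\to B_n$ with
\[ \|\gamma_n(b_{a,n}\otimes1\otimes1)-b_{a,n}\|<1/n,\quad a\in\F. \]
The $^*$-homomorphism induced by $(\gamma_n)_n$ takes $\varphi(a)\otimes1\otimes1$ to $\varphi(a)$ for $a\in\F$.
It therefore carries two-coloured approximations of $\varphi(\cdot)\otimes1\otimes1$ on $\F$ to two-coloured approximations of $\varphi$ on $\F$, as required.
\end{proof}

\end{document}
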